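# Periodic Mean-Field Solutions at Times Linear in the Particle Number: An Exponentially Accurate Trace Formula for Lattice Bosons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spectrum of $N$ interacting bosons on a finite lattice in the mean-field scaling. If the mean-field flow on an energy shell is uniformly hyperbolic, we show that the sum over its periodic solutions gives the many-body density of states up to times $cN$, with error $e^{-cN}$. Earlier error estimates for general nonlinear chaotic systems reach times logarithmic in the semiclassical parameter. Each orbit carries its usual amplitude, multiplied by a truncated series in $1/N$ that equals $1+O(T_\gamma/N)$ for period $T_\gamma$. On three sites, $cN$ is a fixed fraction of the Heisenberg time. In a mixed phase space the same formula holds for the part of the trace carried by any isolated hyperbolic set.

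## I. Introduction

The fine structure of a quantum spectrum is decided at long times. Classical chaos, on the other hand, disperses a wave packet within the Ehrenfest time, which is only logarithmic in the effective Planck constant. Gutzwiller's trace formula [1] is expected to bridge these scales, since it adds the amplitudes of all periodic orbits and so retains interference. The semiclassical theory of level statistics uses it up to the Heisenberg time, at which single levels are resolved.

For bosons on a lattice the effective Planck constant is $1/N$. Engl, Urbina and Richter [2], and independently Dubertrand and Müller [3], expressed the many-body density of states (DOS) through solutions of the mean-field equation that return up to a global phase (see [4] for a review). Their formula is the leading term of a stationary-phase expansion. No error bound is given, and its validity beyond the Ehrenfest time is argued on physical grounds.

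Controlled results cover much shorter times. At fixed time, expansions to all orders follow from the theory of Toeplitz operators [5]. For Anosov flows, Moy recently proved a trace formula up to a small multiple of the logarithmic time, following work of Jakobson, Polterovich and Toth and of Schenck [6]. The longest range we know for a given nonlinear system is due to Faure [7], who reached any fixed multiple of the Ehrenfest time for Anosov maps of the torus. The obstacle is that orbits proliferate exponentially, so errors of order $N^{-k}$ per orbit can be summed only up to times of order $\log N$.

Here we replace $\log N$ by $cN$. We evaluate each orbit with error $e^{CT_\gamma-cN}$, where the constants do not depend on the orbit. The main difficulty lies in the two neutral directions, energy and time along the orbit, in which fluctuations accumulate. We remove it by two exact transformations: an energy filter inside the propagator, and a path integral whose time steps respond to the path.

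Section II fixes the model and the assumptions. Section III treats the smooth and oscillatory parts of the DOS and ends with the main result, Eqs. (26)–(28). Section IV gives examples, Sec. V an extension and a comparison with earlier methods, and Sec. VI our conclusions. Two analytic estimates are proved in the appendices.

## II. Quantum and classical background

We consider $N$ bosons on $L=d+1$ sites with Hamiltonian

$$\hat H=\sum_{q=1}^{r}N^{1-q}:\!w_q(\hat a^\dagger,\hat a)\!:\ . \tag{1}$$

Each $w_q$ is a fixed real-valued polynomial of bidegree $(q,q)$. The case $r=2$ is the general Bose-Hubbard model of [2]. Planck's constant is one, and the eigenvalues are $E_j$.

Unit vectors of $\mathbb C^L$ modulo phase form the phase space $X=\mathbb{CP}^d$. The condensate states $|x\rangle=x^{\otimes N}$ satisfy

$$\int_X|x\rangle\langle x|\,d\mu(x)=1, \tag{2}$$

where $\mu$ is the invariant measure of total mass $\binom{N+d}{d}$. The energy per particle $h=\sum_q w_q(\bar\psi,\psi)$ generates a flow $\Phi_t$ on $X$ through $i\dot\psi=\partial h/\partial\bar\psi$.

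A periodic orbit $\gamma$ of this flow is a solution with $\psi(T_\gamma)=e^{-i\alpha}\psi(0)$. Repetitions count as separate orbits. We write $T_\gamma^\#$ for the primitive period, $M_\gamma$ for the transverse stability matrix, and

$$S_\gamma(e)=\int_0^{T_\gamma}i\bar\psi\cdot\dot\psi\,dt-\alpha,\qquad \frac{dS_\gamma}{de}=T_\gamma, \tag{3}$$

for the action at $h=e$.

**Assumption.** Let $e_0$ be a regular value of $h$. Let $\Lambda\subset h^{-1}(e_0)$ be a compact, uniformly hyperbolic invariant set that is locally maximal in the shell. We distinguish two cases.

- **(A)** $\Lambda$ is the whole shell. We put $O=X$.
- **(B)** $\Lambda$ is any such set, for instance a horseshoe. We take for $O$ a sufficiently small open neighborhood of $\Lambda$.

The set and its periodic orbits continue to sets $\Lambda_e$, with uniform hyperbolicity constants, for $e$ in a small closed interval $I$ centered at $e_0$. There are at most $Ce^{CT}$ orbits of period at most $T$ [8].

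Throughout, $N$ is large and $e\in I$. The positive constants $C,c$ may change from line to line, but never depend on $N$, on the orbit, or on the truncation order $K$. We write

$$\varepsilon(x)=h(x)-e,\qquad \mathcal E_K=(CK/N)^K,\qquad 1\le K\le\kappa N,$$

with $\kappa$ small. Then errors $e^{-cN}$ are $O(\mathcal E_K)$, and $\mathcal E_K$ is itself exponentially small for $K=\lfloor\kappa N\rfloor$.

Our basic object is the filtered propagator

$$W_z(u,s)=\exp\Big[-iu(\hat H-z)-\frac{s}{2N}(\hat H-z)^2\Big],\qquad V_z(t)=W_z(t,t). \tag{4}$$

Here $z=Ne+\lambda$ with $|\lambda|\le2\eta$, and $\eta\ge1$ is a constant to be fixed later. Appendix A proves three facts for $|u|,|s|\le t_1$, where $t_1>0$ does not depend on $\eta$.

First, for unit vectors $x,y$ within a fixed small distance,

$$\langle x|W_z(u,s)|y\rangle=\exp\Big[\sum_{k=0}^{K}N^{1-k}\varphi_k(u,s;\bar x,y)+O(\mathcal E_K)\Big]. \tag{5}$$

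The $\varphi_k$ are holomorphic on a fixed complex domain, where $|\varphi_k|\le C^{k+1}k!$. They are polynomials in $\lambda$, and $\varphi_0$ does not depend on $\lambda$.

Second, for real $u$, $s\ge0$ and all $x,y$,

$$|\langle x|W_z(u,s)|y\rangle|\le C\exp\big\{-cN[\operatorname{dist}(x,\Phi_uy)^2+s\,\varepsilon(y)^2]\big\}. \tag{6}$$

In particular, $-\operatorname{Re}\varphi_0$ is at least $c$ times the square bracket.

Third, at $y=\psi(0)$ and $x=\psi(u)$ on a mean-field solution of energy $e$,

$$\varphi_0=-\int_0^u\bar\psi\cdot\dot\psi\,dt,\qquad d\varphi_0=x\cdot d\bar x+\bar y\cdot dy. \tag{7}$$

We fix a time step $t_0$ such that $4t_0$ is below $t_1$ and below the shortest period. We also require that points separated by a flow time $2t_0$ lie well within the range of (5).

## III. Derivation of the long-time density of states

Put $\zeta=i(\hat H-z)$, so that $V_z(t)=\exp[-t(\zeta-\zeta^2/2N)]$. For $\operatorname{Im}z=\eta$, partial fractions give the exact identity

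$$\frac{i}{z-\hat H}=\frac1\zeta=\int_0^\infty V_z(t)\,dt-\frac1{2N-\zeta}. \tag{8}$$

The filter therefore costs only a term that is regular near the real axis. We split the trace of (8) as $\bar G+G_X$, where

$$\bar G(z)=\operatorname{Tr}\Big[\int_0^{t_0}V_z(t)\,dt-\frac1{2N-\zeta}\Big],\qquad G_O(z)=\int_{t_0}^\infty\operatorname{Tr}\big[(\Pi_OV_z(t/m))^m\big]dt. \tag{9}$$

Here $m=\lceil t/t_0\rceil$ and $\Pi_O=\int_O|x\rangle\langle x|\,d\mu$. In case (A), $\Pi_O=1$. In case (B), $G_O$ retains the field histories that stay in $O$.

To probe the spectrum at time $T$, let $f$ be either of the functions

$$f(E)=e^{-(E-E_0)^2/2}\cos T(E-E_0),\qquad f(E)=e^{-(E-E_0)^2/2}\sin T(E-E_0), \tag{10}$$

with $E_0/N$ in the middle half of $I$. Shifting contours gives exactly

$$\sum_jf(E_j)=\int f\bar\rho\,dE+\tilde\rho_X[f],\qquad \bar\rho=\frac{\operatorname{Re}\bar G}{\pi},\qquad \tilde\rho_O[f]=\frac1\pi\operatorname{Re}\int_{\operatorname{Im}z=\eta}fG_O\,dz. \tag{11}$$

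### A. Smooth part

For real $E=Ne$, the operator in $\bar G$ equals $[1-V_E(t_0)]/\zeta-V_E(t_0)/(2N-\zeta)$. Hence

$$\bar\rho(E)=\frac1{2\pi}\int_{-t_0}^{t_0}\operatorname{Tr}W_E(u,t_0)\,du-\frac1\pi\operatorname{Re}\int_0^\infty e^{-2Nv}\operatorname{Tr}W_E(t_0-v,t_0)\,dv. \tag{12}$$

The shell contains no equilibrium. By (6), the diagonal elements of $W_E(u,t_0)$ are thus at most $Ce^{-cN(u^2+\varepsilon^2)}$ for $|u|\le t_0$. The second term of (12) is then $O(e^{-cN})$: use this bound for $v\le t_0/2$, and $\|W_E\|\le1$ otherwise.

The first term is an integral over the shell of a Laplace integral in $(u,\varepsilon)$. By (7), its phase vanishes and is stationary at the origin. Appendix B gives

$$\bar\rho(E)=\bar\rho_{\rm sc}(E)+O(N^{d-1}\mathcal E_K),\qquad \bar\rho_{\rm sc}(E)=N^{d-1}\sum_{k<K}\rho_k(e)N^{-k}. \tag{13}$$

The leading coefficient is the Weyl term: $d!\,\rho_0(e)$ is the average of $\delta(e-h)$ over $X$.

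### B. Oscillatory part

Take $z=Ne+i\eta$. Expanding the square in (4) gives

$$V_z(t)=e^{-\eta t+\eta^2t/2N}\,W_{Ne}(t-\eta t/N,\,t).$$

For $N\ge\eta^2$, the bound (6) therefore holds for $V_z(t)$ with an extra factor $e^{-\eta t/2}$ and with constants independent of $\eta$. All constants remain independent of $\eta$ until we fix it below.

**Chains and schedules.** Fix $t\ge t_0$ and a base point $x_0$. A *schedule* is a measurable rule that, given $j$ and $x_j$, prescribes the waiting time $\Delta_j\in[t_0/4,2t_0]$ before the next insertion of (2), at a point $x_{j+1}$. The last waiting time is shortened so that the total is $t$, and the chain then closes at $x_0$.

The weight $\prod_j\langle x_{j+1}|V_z(\Delta_j)|x_j\rangle\prod_{j\ge1}d\mu(x_j)$ defines a complex measure $P$ on chains. The *cost* of a chain is

$$\mathcal C=\sum_j\big[\operatorname{dist}(x_{j+1},\Phi_{\Delta_j}x_j)^2+\Delta_j\varepsilon(x_j)^2\big]. \tag{14}$$

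Use half of the exponent in (6) to integrate over the points, last to first, at a constant factor each. The other half gives

$$|P|(\mathcal C\ge\delta^2)\le e^{(C-\eta/2)t-cN\delta^2}. \tag{15}$$

A chain with insertion times $s_j$ also defines a broken curve $x(s)=\Phi_{s-s_j}x_j$ for $s_j\le s<s_{j+1}$.

Two schedules can run together, each reading only its own points. We order all insertions in time and give the merged chain the product weight. *Integrating out the points of either schedule returns exactly the measure of the other.* To see this, hold the second chain fixed and integrate the points of the first, last to first. The time of $x_j$ depends only on earlier points. Once the later points are gone, $x_j$ enters only through $|x_j\rangle\langle x_j|$, and (2) removes it.

Only boundedly many points of one chain lie between consecutive points of the other. Thus (15) also holds for the merged chain. If the merged cost is at most $\delta^2$, both chains have cost at most $C\delta^2$, and their curves are $C\delta$-close.

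**Sorting by periodic orbits.** The *uniform* schedule $\Delta_j=t/m$, with measure $P_{\rm u}$, gives

$$G_O(z)=\int_{t_0}^\infty dt\int d\mu(x_0)\,P_{\rm u}(\text{all }x_j\in O). \tag{16}$$

For $p\in\Lambda_e$, let $\Sigma_p$ be a small disc of points $\exp_py$, with $y\in\mathbb R^{2d-1}$ orthogonal to the flow. For $p\in\gamma$, we say that a chain *follows* $(\gamma,p)$ if $x_0\in\Sigma_p$ and there is an increasing Lipschitz bijection $\theta:[0,t]\to[0,T_\gamma]$ with

$$|\theta'-1|\le\delta_2,\qquad \operatorname{dist}\big(x(s),\Phi_{\theta(s)}p\big)\le\delta_2.$$

We use two classical properties of locally maximal hyperbolic sets [8], both uniform in $t$.

- *Expansivity:* for small $\delta_2$, a chain follows at most one pair $(\gamma,p)$.
- *Closing:* given $\delta_2$, a uniform chain that lies close enough to $\Lambda_e$ and has small enough jumps follows some pair with $\gamma\subset\Lambda_e$.

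Closing applies to all uniform chains in $O$ of sufficiently small cost. Indeed, any limit of such chains as the cost tends to zero is a true orbit of the shell that stays in the isolating neighborhood, and so lies in $\Lambda_e$.

Let $\mathcal U_{\gamma,p}$ be the event that the uniform chain lies in $O$ and follows $(\gamma,p)$. These events are disjoint. For small $\delta$, the integrand of (16) equals $\sum_{\gamma,p}P_{\rm u}(\mathcal U_{\gamma,p})$ up to the error (15).

**A schedule adapted to the orbit.** A uniform chain can drift far along the orbit at little cost, so it is unsuitable for stationary phase. We now compensate for this drift.

Fix $(\gamma,p)$ and an integer $n$ with $\Delta=T_\gamma/n\in(t_0/2,t_0)$. Near $p_j=\Phi_{j\Delta}p$ use the chart

$$x_j=\Phi_{\tau_j}\exp_{p_j}y_j,\qquad |\tau_j|,|y_j|\le\delta_0\le t_0/8.$$

The base point has $\tau_0=0$. For $j\le n-2$, the *adapted* schedule takes $\Delta_j=\Delta-\tau_j$ if $x_j$ is in its chart, and $\Delta_j=\Delta$ otherwise. For $j\ge n-1$ it takes $2t_0$. A point that has run ahead is thus propagated for less time.

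Consider chains with exactly $n$ points, all in their charts. Write the shortened last step as $\Delta-\tau_{n-1}-\tau_n$, so that

$$t=T_\gamma-\sum_{j=1}^n\tau_j.$$

The new variable $\tau_n$ replaces $t$. Put $\xi=(\tau_1,\dots,\tau_n;y_0,\dots,y_{n-1})\in\mathbb R^{2dn}$, with Euclidean norm $|\xi|$. We claim that, for small $\delta_0$ and $|\tau_n|\le\delta_0$,

$$\mathcal C\ge c|\xi|^2,\qquad\text{with }c\text{ independent of }n. \tag{17}$$

Define the section maps by $\Phi_\Delta\exp_{p_j}y=\Phi_{g_j(y)}\exp_{p_{j+1}}\mathcal P_j(y)$. Since $\tau_j$ cancels in $\Phi_{\Delta_j}x_j$, the cost is comparable to

$$\sum_{j=0}^{n-1}\big[|\tau_{j+1}-g_j(y_j)|^2+|y_{j+1}-\mathcal P_j(y_j)|^2+\varepsilon(x_j)^2\big],\qquad y_n=y_0.$$

Linearize this expression. The last terms control the energy components of the $y_j$. The remaining components $y_j^\perp$ obey a periodic recursion $y_{j+1}^\perp-M_jy_j^\perp=\text{source}$, whose source is then controlled in $\ell^2$. Solve it by summing the stable part forward and the unstable part backward. Hyperbolicity makes both kernels decay geometrically, so the solution operator is bounded on $\ell^2$ uniformly in $n$. The first terms then control the $\tau_j$. The nonlinear remainders have $\ell^2$ norm at most $C\delta_0|\xi|$ and can be absorbed. This proves (17).

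**Changing the schedule.** Let $\mathcal A_{\gamma,p}$ be the event that the adapted chain has this form with $|\xi|\le\delta_1$. Here $\delta_1\le\delta_0$ is the radius supplied by Appendix B. Choose $\delta_2$ small compared with $\delta_0$, and then $\delta$ small compared with $\delta_1$ and $\delta_2$. Run the uniform and adapted schedules together. When the merged cost is at most $\delta^2$, the events $\mathcal U_{\gamma,p}$ and $\mathcal A_{\gamma,p}$ coincide, as we now check.

Suppose $\mathcal A_{\gamma,p}$ holds. Then $|\xi|\le C\delta$ by (17). Both curves follow the orbit to accuracy $C\delta$, with $\theta$ interpolating $\theta(s_j)=j\Delta$ linearly. In particular they lie in $O$, so $\mathcal U_{\gamma,p}$ holds.

Suppose $\mathcal U_{\gamma,p}$ holds. The adapted curve then stays within $2\delta_2$ of $\Phi_{\theta(s)}p$. If $\theta(s_j)-j\Delta=O(\delta_2)$, the point $x_j$ lies in its chart, with

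$$y_j=O(\delta_2),\qquad \tau_j=\theta(s_j)-j\Delta+O(\delta_2).$$

For $j\le n-2$ it follows that

$$\theta(s_{j+1})=\theta(s_j)+\Delta-\tau_j+O(\delta_2)=(j+1)\Delta+O(\delta_2).$$

The previous offset has cancelled, so the constants do not grow with $j$. Since $\theta(t)=n\Delta$, the chain has exactly $n$ points and $\tau_n=O(\delta_2)$. Now (17) gives $|\xi|\le C\delta\le\delta_1$, so $\mathcal A_{\gamma,p}$ holds.

The weights of the two events therefore differ by at most the bound (15).

**The orbit integrals.** The integral over $x_0$ and the sum over $p$ combine into an integral along the primitive orbit and over $\Sigma_p$. The adapted chains contribute

$$J_\gamma(z)=\oint dp\int_{|\xi|\le\delta_1}d\xi\,\mathcal J(\xi)\prod_{j=0}^{n-1}\langle x_{j+1}|V_z(\Delta_j)|x_j\rangle. \tag{18}$$

Here $dp$ is flow time, so $\oint dp=T_\gamma^\#$, and $\mathcal J$ is the product of the densities of $\mu$ in these coordinates.

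Both events require $T_\gamma/2\le t\le2T_\gamma$. By (6) and (17), $|J_\gamma|\le e^{(C-\eta/4)T_\gamma}$. The error from changing the schedule obeys the same bound with an additional factor $e^{-cN}$. We now fix $\eta$ large enough to sum these bounds over all orbits. For every cutoff $T_*\ge0$,

$$G_O(Ne+i\eta)=\sum_{T_\gamma\le T_*}J_\gamma+O(e^{-T_*}+e^{-cN}). \tag{19}$$

The cutoff refers to the periods at $e_0$, so the same orbits are used throughout $I$. This is allowed because periods vary by at most a factor two over a small $I$.

By (5), the integrand of (18) has the form

$$N^{dn}\exp\Big[iNS_\gamma+\sum_{k=0}^KN^{1-k}F_k(\xi)+O(n\mathcal E_K)\Big]. \tag{20}$$

Each $F_k$ is a sum of $n$ nearest-neighbor terms, holomorphic on a fixed polydisc and bounded there by $C^{k+1}k!$. The analytic densities and the expansion of $\binom{N+d}{d}$ are included in them.

By (3) and (7), $F_0(0)=0$; the phase $\alpha$ comes from the closing link. Equation (7) also gives $dF_0(0)=\sum_jd|x_j|^2=0$. By (6) and (17), $\operatorname{Re}F_0\le-c|\xi|^2$. Appendix B now yields, for $|\lambda|\le2\eta$,

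$$J_\gamma=e^{iNS_\gamma(e)}\sum_{k<K}A_k(e,\lambda)N^{-k}+O(e^{CT_\gamma}\mathcal E_K),\qquad |A_k|\le e^{CT_\gamma}(Ck)^k. \tag{21}$$

The coefficients $A_k=\oint a_k\,dp$ are independent of $N$. Each $a_k$ is a finite sum of Gaussian moments built from derivatives of the $\varphi_l$ along $\gamma$.

### C. The amplitude and the Maslov phase

The coefficient $a_0$ is the limit of the inner integral in (18), with $e^{iNS_\gamma}$ removed, at fixed $\gamma$ and with $\xi$ scaled by $N^{-1/2}$. In this limit, fluctuations about a condensate evolve under the unitary Bogoliubov propagator, which quantizes the linearized flow [9].

The states $|x_j\rangle$ become ordinary coherent states $|v_j\rangle$ on the tangent spaces. The operator $(\hat H-Ne)/\sqrt N$ becomes the linear observable $\hat\varepsilon$ that generates translations along the orbit. The $j$th link becomes

$$e^{i\lambda\Delta}\langle v_{j+1}|\mathcal M_j\,e^{i\tau_j\hat\varepsilon-\Delta\hat\varepsilon^2/2}|v_j\rangle,$$

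where the Bogoliubov propagator $\mathcal M_j$ conserves $\hat\varepsilon$. The last link has an extra factor $e^{i\tau_n\hat\varepsilon}$.

Integration over $\tau_n$ gives $2\pi\delta(\hat\varepsilon)$. This sets the exponential in the last link to one, after which $v_{n-1}$ integrates out by completeness. Continuing backward, and writing $\mathcal M=\mathcal M_{n-1}\cdots\mathcal M_0$, we find

$$a_0=2\pi e^{i\lambda T_\gamma}\int\frac{d\tau\,d\varepsilon\,dv_\perp}{(2\pi)^d}\,\delta(\tau)\,\langle v|\delta(\hat\varepsilon)\mathcal M|v\rangle.$$

The coherent states factor between the complex line spanned by the flow direction and its orthogonal complement. On $\hat\varepsilon=0$, the operator $\mathcal M$ acts as a metaplectic operator $\mathcal M_\perp$ for $M_\gamma$. The longitudinal factor is the integral of a normalized Gaussian and equals one. The transverse factor is the trace of $\mathcal M_\perp$, whose modulus is the standard $|\det(M_\gamma-1)|^{-1/2}$. Thus

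$$a_0=\frac{e^{i\lambda T_\gamma+i\vartheta_\gamma}}{\sqrt{|\det(M_\gamma-1)|}},\qquad \vartheta_\gamma=\arg\operatorname{Tr}\mathcal M_\perp. \tag{22}$$

The phase $\vartheta_\gamma$ contains the Maslov phase and the ordering terms that [2] places in the action through shifts such as $N\to N+L/2$.

Moving $p$ conjugates $\mathcal M_\perp$, so $a_0$ does not depend on $p$. We may therefore average the relative bound (B2) over $p$:

$$Z_\gamma(e):=\sum_{k<K}\frac{A_k(e,0)}{A_0(e,0)}N^{-k},\qquad |Z_\gamma-1|\le e^{CT_\gamma/N}-1. \tag{23}$$

### D. Return to real energies

It remains to move the orbit sum from $\operatorname{Im}z=\eta$ to the real axis. Fix $\gamma$, and write the same $z$ as $Ne+\lambda$ and as $N(e+\nu/N)+(\lambda-\nu)$, with $\nu$ real and bounded.

In either description, $J_\gamma$ equals the weight of the uniform chains following $\gamma$, up to an exponentially small error. The weight of each chain depends only on $z$. The two sets of chains agree at small cost, because closing and expansivity then force a chain in either set to follow $\gamma$ much more closely than $\delta_2$.

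The two expansions (21) therefore agree to all orders, whichever admissible $n$ is used. Their coefficients are smooth in $e$. Differentiating at $\nu=0$ and using (3) gives

$$\partial_eA_{k-1}=(\partial_\lambda-iT_\gamma)A_k,\qquad A_{-1}=0. \tag{24}$$

On the rectangle $E=Ne\in NI$, $0\le\eta'\le\eta$, define

$$R_\gamma(E+i\eta')=e^{iNS_\gamma(e)}\sum_{k<K}A_k(e,i\eta')N^{-k}.$$

This function is $O(e^{CT_\gamma})$. By (24), its Cauchy–Riemann derivative telescopes:

$$(\partial_E+i\partial_{\eta'})R_\gamma=e^{iNS_\gamma}N^{-K}(\partial_\lambda-iT_\gamma)A_K=O(e^{CT_\gamma}\mathcal E_K). \tag{25}$$

The last bound is Cauchy's inequality in $\lambda$ applied to (21).

Insert (19) and (21) into (11), and apply Stokes' theorem to $fR_\gamma\,dz$ on the rectangle. In the strip, $|f|\le Ce^{\eta|T|-(E-E_0)^2/2}$. The vertical sides and the region $E\notin NI$ thus carry a factor $e^{-cN^2}$. On the real axis we are left with

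$$\boxed{\ \tilde\rho_{\rm sc}(E)=\sum_{\gamma\subset\Lambda_e,\ T_\gamma\le T_*}\frac{T_\gamma^\#}{\pi\sqrt{|\det(M_\gamma-1)|}}\operatorname{Re}\big[Z_\gamma\,e^{i(NS_\gamma+\vartheta_\gamma)}\big]\ } \tag{26}$$

evaluated at $e=E/N$. Collecting the errors gives, for all $T$, all $T_*\ge0$ and $1\le K\le\kappa N$,

$$\Big|\tilde\rho_O[f]-\int_{NI}f\tilde\rho_{\rm sc}\,dE\Big|\le Ce^{\eta|T|}\Big[e^{-T_*}+e^{CT_*}\Big(\frac{CK}{N}\Big)^K\Big]. \tag{27}$$

Finally, choose $K=\lfloor\kappa N\rfloor$ and $T_*=bN$, with $b$ so small that the bracket is exponentially small. Together with (11), (13) and (23), this proves the following statement.

**Main result.** *There are constants $\kappa,b,c,C>0$ such that, in case (A), for all large $N$ and the test functions (10),*

$$\boxed{\ \Big|\sum_jf(E_j)-\int_{NI}f\,(\bar\rho_{\rm sc}+\tilde\rho_{\rm sc})\,dE\Big|\le e^{-cN}\quad\text{for all }|T|\le cN.\ } \tag{28}$$

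*In case (B), the left side of (27) is at most $e^{-cN}$ in the same range. In both cases, every orbit in the sum satisfies $|Z_\gamma-1|\le CT_\gamma/N$.*

Setting $Z_\gamma=1$ gives the leading-order formula of [2]. Its individual terms are thus asymptotically correct for all periods $o(N)$. The corrections must still be kept in (28), because exponentially many terms are added.

## IV. Three sites

For $L=3$, Eq. (13) gives the Heisenberg time $2\pi\rho_0N$, so (28) covers a fixed fraction of it. Averaging (28) over $|T|\le cN$ with a triangular weight replaces the cosine in (10) by a Fejér kernel of width of order $1/(cN)$. Periodic orbits thus give the DOS, smoothed over a *bounded* number of mean level spacings, with exponentially small error.

Case (A) occurs within the class (1). Givental [10] constructed Lagrangian embeddings in $\mathbb R^4$ of closed nonorientable surfaces of negative Euler characteristic. Scale one into a Darboux ball of $\mathbb{CP}^2$ and give it a metric of curvature $-1$. By Weinstein's theorem, a neighborhood of the surface is symplectomorphic to a neighborhood of the zero section of its cotangent bundle.

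Take the kinetic energy there, and extend it to a smooth function that is positive off the surface. A sufficiently low positive level set carries the geodesic flow, which is Anosov. The polynomials $w_q$ are dense in $C^2(\mathbb{CP}^2)$, and having a regular Anosov shell is a $C^2$-open condition. Hence, for some finite $r$, case (A) holds for a nonempty open set of Hamiltonians (1). We claim no novelty for this geometric construction.

Case (B) occurs in the ordinary two-body Bose-Hubbard trimer. Hennig et al. [11] established homoclinic chaos in its mean-field equation by Melnikov's method, with one site weakly coupled to the other two. A transverse homoclinic orbit yields a horseshoe $\Lambda$ by the Smale–Birkhoff theorem.

## V. Extensions and comparison with earlier methods

The derivation also gives exponential accuracy at bounded times under the assumptions of [2], with no hyperbolicity. Let $e$ be regular and let $T>0$ be fixed and not a period. Suppose every orbit of the shell with $T_\gamma<T$ has $\det(M_\gamma-1)\ne0$. Then, at $E=Ne$,

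$$\sum_je^{-T(E_j-E)^2/2N}\,\frac{\sin T(E_j-E)}{\pi(E_j-E)}=\bar\rho_{\rm sc}(E)+\tilde\rho_{\rm sc}(E)+O(e^{-cN}). \tag{29}$$

Here (26) runs over all orbits with $T_\gamma<T$, stable or unstable, and $K=\lfloor\kappa N\rfloor$. The constants now depend on $T$ and $e$.

To see this, take $t_0<T$ and use the identity (12) with $T$ in place of $t_0$. The left side of (29) equals $\bar\rho+\pi^{-1}\operatorname{Re}\int_{t_0}^T\operatorname{Tr}V_E\,dt$ plus the corresponding $v$-integral. That integral is exponentially small by the argument for (15), since no closed chain of length near $T$ has small cost. There are finitely many relevant orbits, so compactness replaces closing and expansivity. The condition $\det(M_\gamma-1)\ne0$ makes the periodic recursion invertible and gives (17). Sections III B and III C then apply directly on the real axis.

For fixed $K$ and $T_*$ proportional to $\log N$, Eq. (27) gives any power accuracy at any multiple of the Ehrenfest time. This is the counterpart for flows of Faure's theorem [7]. The results of [6,7] need only smoothness, whereas ours uses the polynomial form of (1).

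Formulas valid at all times exist for special systems, such as hyperbolic surfaces and cat maps [12]. They also exist for operators constructed from the classical transfer operator [13]. Those operators are determined by the classical dynamics, while here the many-body Hamiltonian is prescribed.

Several of our tools have precedents. Exponentially accurate truncation goes back to analytic microlocal analysis and its Toeplitz version [14]. It gives quantization rules in one degree of freedom [15], which corresponds to $L=2$. Localizing a long-time trace near each orbit is the strategy of [7]. The adapted schedule is related to Bogomolny's surface-of-section method [16]. Diagrammatic corrections to orbit amplitudes were computed by Gaspard and Alonso [17], and Laplace integrals in large dimension were studied by Helffer and Sjöstrand [18].

## VI. Conclusions

For hyperbolic mean-field dynamics, the many-body trace formula holds up to times proportional to $N$ with exponentially small error. Instability, which limits wave-packet methods, here supplies the uniform bound (17) that controls fluctuations around arbitrarily long orbits.

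The result has three limitations. The number of sites is fixed. The constant $c$ is not explicit, so we do not claim to resolve single levels. Finally, the long-time formula for the *full* DOS needs an Anosov shell. We have exhibited such shells with $r$-body interactions, but do not know whether two-body models with $L\ge3$ have them. For those models we obtain the long-time formula for each isolated hyperbolic set, and (29) for the full spectrum.

## Appendix A: The short-time propagator

**Expansion.** Represent states as polynomials in $Y=\bar x$, so that $\hat a^\dagger\to Y$, $\hat a\to\partial_Y$ and $|y\rangle\to(Y\cdot y)^N$. Write $\hbar=1/N$. The exponent in (4) is $\mathsf P/\hbar$, where $\mathsf P$ is linear in $(u,s)$ and polynomial in $Y$, $\hbar$, $\hbar\lambda$ and $\hbar\partial_Y$. Its differential order is at most $R=2r$.

Take complex $|u|,|s|\le1$, introduce a scale parameter $\sigma$, and expand

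$$e^{\sigma\mathsf P/\hbar}(Y\cdot y)^N=e^{\omega/\hbar},\qquad \omega=\sum_m\sigma^m\omega_m,\qquad \omega_0=\log(Y\cdot y).$$

Then $\partial_\sigma\omega=e^{-\omega/\hbar}\mathsf Pe^{\omega/\hbar}$. The right side is a finite sum, with polynomial coefficients, of products

$$\prod_{i=1}^l\hbar^{|\alpha_i|-1}\partial_Y^{\alpha_i}\omega,\qquad |\alpha_i|\ge1,\quad\sum_i|\alpha_i|\le R.$$

This recursion defines $\omega_m$ as a polynomial in $\hbar$, which we now allow to be complex.

Work on small polydiscs where $|Y\cdot y-1|\le1/2$. Let $\|g\|_p=\sup\ell(Y)^p|g|$, where $\ell\le1$ is the distance to the boundary. Cauchy's inequality gives Nagumo's estimate $\|\partial g\|_{p+1}\le3(p+1)\|g\|_p$.

Put $B_m=\max(m,1)\|\omega_m\|_{Rm}$. For $m\le M$ and $|\hbar|\le1/\max(M,2\eta)$, we have $\|\hbar^{|\alpha|-1}\partial^\alpha\omega_m\|_{Rm+|\alpha|}\le CB_m$. Therefore

$$B_{m+1}\le C\sum_{l=0}^R\ \sum_{m_1+\dots+m_l=m}B_{m_1}\cdots B_{m_l},$$

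with $C$ independent of $M$ and $\eta$. These numbers are majorized by the Taylor coefficients of the analytic solution of $B=B_0+C\sigma(1+B+\dots+B^R)$. On smaller polydiscs we obtain

$$|\omega_m|\le C^{m+1}\quad\text{for }|\hbar|\le1/m',\qquad m'=\max(m,2\eta). \tag{A1}$$

For $|\sigma|\le\sigma_1=1/(2C)$, define $\varphi_k=\sum_m\sigma^m[\hbar^k]\omega_m$. Cauchy's inequality gives $|\varphi_k|\le C\sum_m2^{-m}m'^k\le C^{k+1}k!$.

Let $\Omega=\sum_{m\le N}\sigma^m\omega_m$ at $\hbar=1/N$. Use the Schwarz lemma in $\hbar$ for $m\le N$, and the coefficient bounds for $m>N$. This gives

$$\Big|\Omega-\sum_{k\le K}\varphi_kN^{-k}\Big|\le C(K+2)\sum_m2^{-m}(m'/N)^{K+1}\le\mathcal E_K/N.$$

The exact matrix element and $e^{N\Omega}$ agree through order $\sigma^N$. Both are bounded by $e^{CN}$ for $|\sigma|\le\sigma_1$, and $|e^{N\Omega}|\ge e^{-CN}$, with $C$ independent of $\eta$. Their relative difference is thus at most $2e^{2CN}(|\sigma|/\sigma_1)^N$. This is below $e^{-N}$ for $|\sigma|\le t_1$ with $t_1$ small. Absorbing $\sigma$ into $(u,s)$ proves (5).

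**Classical phase.** The function $\varphi_0$ solves the Hamilton–Jacobi equation with symbol $-iu(h-e)-s(h-e)^2/2$. For real $u$ and $s\varepsilon(y)=0$, the characteristic starting at $Y=\bar y$ is the real mean-field solution: $Y=\bar\psi$ and $\partial_Y\varphi_0=\psi$. Along it,

$$\varphi_0=-\int_0^u\bar\psi\cdot\dot\psi\,dt-iu\varepsilon,$$

which is imaginary. On the shell, the derivatives $\partial_u\varphi_0=-i\varepsilon$ and $\partial_s\varphi_0=-\varepsilon^2/2$ vanish.

For $s\ge0$ we have $\|W_{Ne}\|\le1$, so $\operatorname{Re}\varphi_0\le\log|Y|+\log|y|$. Equality holds on these characteristics. The differentials of the two sides therefore agree there, which fixes the holomorphic differential $d\varphi_0$. This proves (7).

**Gaussian bound.** The function $\Psi=-\operatorname{Re}\varphi_0$ is real analytic near the diagonal of $X\times X$ and nonnegative for $s\ge0$. At $u=s=0$ it equals $-\log|\bar x\cdot y|$. For small $u,s$ it therefore has a unique nondegenerate minimum in $x$, at a point $x_*$ with value $\Psi_*$, and

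$$\Psi\ge\Psi_*+c\operatorname{dist}(x,x_*)^2.$$

Both $x_*$ and $\Psi_*$ are analytic in $(u,s,y,e)$. Letting $e$ vary makes $\varepsilon(y)$ an independent coordinate.

When $s\varepsilon=0$, we have just seen that $x_*=\Phi_uy$ and $\Psi_*=0$. Hence $\operatorname{dist}(x_*,\Phi_uy)\le Cs|\varepsilon|$, and $\Psi_*$ is divisible by $s\varepsilon$. Being nonnegative for both signs of $\varepsilon$, it is divisible by $s\varepsilon^2$. At $u=s=0$ we have $\partial_s\Psi_*=\varepsilon^2/2$, so $\Psi_*\ge s\varepsilon^2/4$ for small $t_1$. This proves (6) near the diagonal.

Now let $x$ be at least a fixed distance from $y$. The $m$th term of the exponential series for $W$ moves at most $Rm$ particles out of the mode $y$. For small fixed $\beta>0$, the binomial tail bound shows that the component of $|x\rangle$ with at most $\beta N$ such particles is exponentially small. For small $t_1$, this outweighs the sum $e^{CNt_1}$ of the norms of all terms. The terms with $m>\beta N/R$ contribute at most $\sum_{m>\beta N/R}(CNt_1)^m/m!$, which is also exponentially small. This completes the proof of (6).

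## Appendix B: Stationary phase in many dimensions

Let $\xi\in\mathbb R^D$ consist of $n$ blocks of fixed size, indexed cyclically. Let $F_k=\sum_jF_{k,j}(\xi_j,\xi_{j+1})$, with $F_{k,j}$ holomorphic and bounded by $C^{k+1}k!$ on a fixed polydisc. Assume $F_0(0)=0$, $dF_0(0)=0$, and $\operatorname{Re}F_0\le-c|\xi|^2$ for small real $\xi$.

We show that there are $\delta_1,\kappa>0$ independent of $n$, with $\delta_1$ determined by the bounds on $F_0$, such that

$$N^{D/2}\int_{|\xi|\le\delta_1}e^{\sum_{k\le K}N^{1-k}F_k+O(n\mathcal E_K)}\,d\xi=\sum_{k<K}a_kN^{-k}+O(C^n\mathcal E_K), \tag{B1}$$

where $|a_k|\le C^n(Ck)^k$, and

$$\sum_{1\le k<K}|a_k/a_0|\,N^{-k}\le e^{Cn/N}-1. \tag{B2}$$

**Proof of (B1).** Write $F_0=-\xi\cdot Q\xi/2+O(|\xi|^3)$. The remainder is uniform in $n$, also for complex $\xi$, since $\sum_j|\xi_j|^3\le|\xi|^3$. Moreover $\operatorname{Re}Q\ge c$ and $\|Q\|\le C$. For real $\chi$, define

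$$\mathcal F(w,\chi)=\exp\sum_{k=0}^Kw^{2k-2}F_k(w\chi),\qquad w_\chi=\min\big\{2\delta_1/|\chi|,\ (C'K)^{-1/2}\big\}.$$

Choose $\delta_1$ small and $C'$ large. Then $\mathcal F$ is holomorphic for $|w|\le w_\chi$. There the $k=0$ term has real part at most $-c|\chi|^2$. The other terms sum to $O(n)$, because $k!\le K^{k-1}$ for $1\le k\le K$. Thus $|\mathcal F|\le C^ne^{-c|\chi|^2}$.

Set $w=N^{-1/2}$ and take $\kappa\le1/(4C')$. The integration domain $|\chi|\le\delta_1\sqrt N$ is then exactly the set where $w\le w_\chi/2$. On it, Cauchy's inequality bounds the Taylor remainder after degree $2K-1$ by

$$2C^ne^{-c|\chi|^2}(2w/w_\chi)^{2K}.$$

Outside it, the same expression bounds the Taylor polynomial. Since $|\chi|^{2K}e^{-c|\chi|^2/2}\le(CK)^K$, the integral of this bound over $\mathbb R^D$ is $O(C^n\mathcal E_K)$.

Odd Taylor coefficients integrate to zero, because $\mathcal F(-w,-\chi)=\mathcal F(w,\chi)$. The even ones define the $a_k$, which obey the stated bound by the same Cauchy estimate. The term $O(n\mathcal E_K)$ changes the integral by at most $C^n(e^{Cn\mathcal E_K}-1)$, which is again $O(C^n\mathcal E_K)$. This proves (B1).

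**Proof of (B2).** For small fixed $\beta$, $\|1-\beta Q\|\le1-c$. Since $Q$ is banded, the series $Q^{-1}=\beta\sum_l(1-\beta Q)^l$ shows that the entries of $Q^{-1}$ decay exponentially with cyclic distance. Their absolute row sums are therefore bounded uniformly in $n$.

By Wick's theorem, as formal series,

$$\sum_ka_kN^{-k}=a_0\exp\sum_{m\ge1}\beta_mN^{-m},$$

where $\beta_m$ is a sum over connected graphs with propagator $Q^{-1}$. A vertex from $F_k$ with $l$ legs has order $k-1+l/2\ge1/2$. At each site, its coefficients have absolute sum at most $C^{k+l+1}k!$.

A graph of order $m$ with $V$ vertices and $U$ edges has $V\le2m$ and $U+\sum_vk_v=m+V$. There are at most $C^m$ choices of vertex types and at most $2^UU!$ pairings. Summing over vertex positions along a spanning tree gives a factor $nC^m$. Including the factor $1/V!$ from the exponential,

$$|\beta_m|\le nC^m\max\frac{U!\prod_vk_v!}{V!}\le nC^m\max_{V\le2m}\frac{(m+V)!}{V!}\le nC^mm!.$$

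For $K\le\kappa N$ this gives $\sum_{1\le m<K}|\beta_m|N^{-m}\le Cn/N$. Exponentiating proves (B2).

## References

[1] M. C. Gutzwiller, J. Math. Phys. **12**, 343 (1971).

[2] T. Engl, J. D. Urbina and K. Richter, Phys. Rev. E **92**, 062907 (2015).

[3] R. Dubertrand and S. Müller, New J. Phys. **18**, 033009 (2016).

[4] J. D. Urbina and K. Richter, arXiv:2604.12745.

[5] D. Borthwick, T. Paul and A. Uribe, Ann. Inst. Fourier **48**, 1189 (1998); L. Ioos, arXiv:1905.03027; L. Charles and Y. Le Floch, arXiv:2009.05279.

[6] J. Moy, arXiv:2610.09046, and references in its Sec. 1.2.

[7] F. Faure, Ann. Inst. Fourier **57**, 2525 (2007), arXiv:nlin/0610004.

[8] R. Bowen, Amer. J. Math. **94**, 1 (1972); R. Bowen and P. Walters, J. Differential Equations **12**, 180 (1972); T. Fisher and B. Hasselblatt, *Hyperbolic Flows* (EMS, 2019).

[9] K. Hepp, Commun. Math. Phys. **35**, 265 (1974); M. Lewin, P. T. Nam and B. Schlein, Amer. J. Math. **137**, 1613 (2015).

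[10] A. B. Givental, Funct. Anal. Appl. **20**, 197 (1986).

[11] D. Hennig et al., Phys. Rev. E **51**, 2870 (1995).

[12] A. Selberg, J. Indian Math. Soc. **20**, 47 (1956); J. P. Keating, Nonlinearity **4**, 309 (1991).

[13] F. Faure and M. Tsujii, Astérisque **375** (2015); F. Faure, arXiv:2612.51051.

[14] J. Sjöstrand, Astérisque **95** (1982); O. Rouby, J. Sjöstrand and S. Vũ Ngọc, arXiv:1808.00199; A. Deleporte, arXiv:1812.07202; L. Charles, arXiv:1912.06819.

[15] A. Deleporte and Y. Le Floch, arXiv:2504.00965.

[16] E. B. Bogomolny, Nonlinearity **5**, 805 (1992).

[17] P. Gaspard and D. Alonso, Phys. Rev. A **47**, R3468 (1993).

[18] B. Helffer and J. Sjöstrand, Astérisque **210**, 135 (1992).
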